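\documentclass[a4paper,11pt]{amsproc}
\usepackage{amssymb,amsmath,amsthm,booktabs,float,enumerate}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Remark}[Theorem]{Remark}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\w}{\mathsf{W}}
\newcommand{\T}{\mathsf{T}}
\DeclareMathOperator{\tr}{tr}

\title[Private simultaneous messages of linear size]{Private simultaneous messages of linear size from entanglement and binary symplectic spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
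We determine, up to a constant factor, the communication cost of the worst Boolean function for two-player private simultaneous messages and for perfect conditional disclosure of secrets, when the players share entanglement. For inputs of length $n$, every function can be evaluated with perfect correctness and perfect privacy using $4n+2$ classical bits, or $2n+2$ qubits. A secret can be disclosed under any predicate using $2n+3$ bits. The best general bounds known to us were $O(2^{n/2})$ and $2^{O(\sqrt{n\log n})}$, respectively. We also prove lower bounds of $3n-5$ and $n-2$ bits for explicit functions.

The protocols are phrased in terms of the correspondence between matrices of low $2$-rank and point sets of binary symplectic polar spaces. Classically, the Oddtown bound forces some bipartite graphs on $2^n+2^n$ vertices into a space of exponential rank. We show that two entangled players can place every such graph in the space of rank $n+1$, which is optimal up to an additive constant.
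\end{abstract}

\maketitle

\section{Introduction}

A basic question in information-theoretic cryptography is how much communication is needed to keep a computation private. Its simplest form is the model of \emph{private simultaneous messages} (PSM), introduced by Feige, Kilian and Naor \cite{FKN} and developed by Ishai and Kushilevitz \cite{IK}. Alice has an input $x\in\F_2^n$, Bob has an input $y\in\F_2^n$, and they share a random string. Each sends one message to a referee, who must learn $f(x,y)$ and nothing else. Without privacy, $2n$ bits are enough. With privacy, the general protocol in \cite{FKN} uses $O(2^n)$ bits, which Beimel, Ishai, Kumaresan and Kushilevitz \cite{BIKK} improved to $O(2^{n/2})$. In the other direction, Applebaum, Holenstein, Mishra and Shayevitz \cite{AHMS} proved that almost all functions need $3n-O(\log n)$ bits. Locating the cost of the worst function in this exponential gap is a long-standing open problem.

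A similar gap occurs for \emph{conditional disclosure of secrets} (CDS), introduced by Gertner, Ishai, Kushilevitz and Malkin \cite{GIKM}. Here the referee knows $x$ and $y$, and should learn a secret bit if and only if $f(x,y)=1$. The general upper bound of $O(2^{n/2})$ by Gay, Kerenidis and Wee \cite{GKW} was reduced to $2^{O(\sqrt{n\log n})}$ by Liu, Vaikuntanathan and Wee \cite{LVW}, while the known lower bounds are linear \cite{AV}.

Both models have been studied with quantum resources. Kawachi and Nishimura \cite{KN} introduced PSM with quantum messages and with shared entanglement. They showed that almost all functions need $(3-o(1))n$ qubits if the players share only randomness, and that entanglement helps for certain special functions. Allerstorfer et al.\ \cite{ABMSV} connected both models to non-local quantum computation and position verification, and Asadi et al.\ \cite{AKLMPW} proved lower bounds for quantum CDS. There are also entangled protocols whose cost depends on the size and $T$-depth of a circuit for $f$, see \cite{ABMSV,GMPY}. For an arbitrary function, however, we know of no earlier improvement on the classical upper bounds, even with unlimited entanglement.

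\textit{In this paper}, we close the exponential gap in the entangled setting. Our first result shows that every function has a protocol of linear size. The referee shares neither randomness nor entanglement with the players, and in part (i) the referee is entirely classical.

\begin{Theorem}\label{thm:psm}
Every function $f\colon\F_2^n\times\F_2^n\to\F_2$ has perfectly correct and perfectly private PSM protocols with shared entanglement in which
\begin{enumerate}[(i)]
\item each player sends $2n+1$ classical bits;
\item each player sends $n+1$ qubits.
\end{enumerate}
\end{Theorem}

With quantum messages, the total length thus exceeds that of the two inputs by only two. In particular, the lower bound of \cite{KN} does not extend to shared entanglement, and entanglement lowers the cost of almost all functions. We obtain a similar result for conditional disclosure.

\begin{Theorem}\label{thm:cds}
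Every function $f\colon\F_2^n\times\F_2^n\to\F_2$ has a perfectly correct and perfectly private CDS protocol with shared entanglement in which the players send $2n+3$ classical bits in total.
\end{Theorem}

In Section \ref{sec:spectral}, we use spectral arguments to show that these bounds have the right order.

\begin{Theorem}\label{thm:lower}
Let $n\geq 2$. For perfectly correct and perfectly private protocols with classical messages and arbitrary shared entanglement,
\begin{enumerate}[(i)]
\item there is an explicit function for which every PSM protocol costs at least $3n-5$ bits;
\item every CDS protocol for the inner product $x\cdot y$ costs at least $n-2$ bits.
\end{enumerate}
\end{Theorem}

Therefore the cost of the worst function is $\Theta(n)$ in both models (see Table \ref{table:overview}). The amount of entanglement that we use is $O(4^n)$ EPR pairs, which is linear in the size of the truth table of $f$.

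Our geometric language follows the work of Bamberg, Bishnoi, Ihringer and Ravi \cite{BBIR} on partial $m$-ovoids. They pass between graphs of low $2$-rank, Oddtown families and point sets of the symplectic polar space $\w(2r-1,2)$, and they use this to place Cayley graphs of elementary abelian $2$-groups in polar spaces of small rank. Such a placement is also what a private protocol needs. If the players can turn their inputs into points that are orthogonal precisely when $f(x,y)=0$, then they can randomise these points so that only the value of the form remains visible. The obstacle is the Oddtown bound, by which the rank of the polar space may have to be as large as $2^{n-1}$. In Section \ref{sec:constructions}, we show that this obstacle disappears when the points are outcomes of measurements on an entangled state. We write $\omega$ for the symplectic form.

\begin{Theorem}\label{thm:embedding}
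For every $f\colon\F_2^n\times\F_2^n\to\F_2$, two players who share $4^n+2n$ EPR pairs and receive $x$ and $y$ can output, without communication, points
\[
P=(x,1;\,t,\alpha)\qquad\text{and}\qquad P'=(y,1;\,t',\beta)
\]
of $\w(2n+1,2)$, where $t,t'\in\F_2^n$ and $\alpha,\beta\in\F_2$, such that $\omega(P,P')=f(x,y)$ with probability $1$.
\end{Theorem}

The rank $n+1$ cannot be lowered by more than two, see Proposition \ref{prop:rank}. That entanglement can overcome the $2$-rank bound in a symplectic space was first seen by Leung et al.\ \cite{LMMOR}, who used the root system $E_7$ in the case of $\w(5,2)$. The closest result to Theorem \ref{thm:embedding} that we know is the quantum equivalence of Hadamard matrices of the same order, due to Gromada \cite{Gromada} and to Chan and Martin \cite{CM}. We compare the two in Remark \ref{rem:hadamard}. Our proof is explicit and does not depend on these results.

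\section{Background on private protocols and binary symplectic spaces}\label{sec:background}

Throughout, logarithms are to base $2$ and $x\cdot y$ is the standard dot product over $\F_2$. Alice and Bob share a finite-dimensional state that does not depend on their inputs. Each applies a local operation depending on their own input and sends the result to the referee. Shared random bits can be obtained by measuring EPR pairs, so we use them freely. If the messages are classical and lie in sets $\cA$ and $\cB$, then the \emph{cost} of the protocol is $\log|\cA|+\log|\cB|$. If they are quantum, the cost is the total number of qubits.

\begin{Definition}[PSM]
A protocol is a \emph{PSM protocol} for $f$ if:
\begin{enumerate}[(i)]
\item the referee can determine $f(x,y)$ from the two messages with probability $1$;
\item the joint distribution, or joint state, of the messages depends only on $f(x,y)$.
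\end{enumerate}
\end{Definition}

\begin{Definition}[CDS]
Suppose that Alice also has a secret $s\in\F_2$ and that the referee knows $x$ and $y$. A protocol is a \emph{CDS protocol} for $f$ if:
\begin{enumerate}[(i)]
\item when $f(x,y)=1$, the referee can determine $s$ with probability $1$;
\item when $f(x,y)=0$, the joint distribution of the messages does not depend on $s$.
\end{enumerate}
\end{Definition}

The following table compares the bounds on the cost of the worst function. The lower bound for qubits with entanglement does not use privacy. Cleve, van Dam, Nielsen and Tapp \cite{CDNT} showed that Alice must send at least $n/2$ qubits for Bob to compute $x\cdot y$ without error, whatever entanglement they share. This applies to each player after merging the referee with the other one.

\begin{table}[H]
\caption{The cost of the worst function. Entries without a reference are proved in this paper.}\label{table:overview}
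\begin{tabular}{lcccc}
\toprule
&\multicolumn{2}{c}{Shared randomness}&\multicolumn{2}{c}{Shared entanglement}\\
Model&Lower&Upper&Lower&Upper\\
\midrule
PSM, bits&$3n-O(\log n)$ \cite{AHMS}&$O(2^{n/2})$ \cite{BIKK}&$3n-5$&$4n+2$\\
PSM, qubits&$(3-o(1))n$ \cite{KN}&$O(2^{n/2})$ \cite{BIKK}&$n$ \cite{CDNT}&$2n+2$\\
CDS, bits&$\Omega(n)$ \cite{AV}&$2^{O(\sqrt{n\log n})}$ \cite{LVW}&$n-2$&$2n+3$\\
\bottomrule
\end{tabular}
\end{table}

For classical messages, purification and Naimark's theorem allow us to assume that the shared state is a unit vector $\Phi$ and that the players perform projective measurements $(A_x^a)_{a\in\cA}$ and $(B_y^b)_{b\in\cB}$. Put
\[
u_{x,a}=(A_x^a\otimes I)\Phi,\qquad v_{y,b}=(I\otimes B_y^b)\Phi .
\]
The messages $(a,b)$ then occur with probability $\langle u_{x,a},v_{y,b}\rangle$. For fixed $x$, the vectors $u_{x,a}$ are pairwise orthogonal, and $\|u_{x,a}\|^2$ is the probability that Alice sends $a$. The same holds for Bob.

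\subsection{The $2$-rank bound}

The points of $\w(2r-1,2)$ are the nonzero vectors $(a;t)\in\F_2^r\times\F_2^r$, and its form is
\[
\omega\bigl((a;t),(b;t')\bigr)=a\cdot t'+b\cdot t .
\]
This form is the polarisation of the hyperbolic quadratic form $Q(a;t)=a\cdot t$, that is,
\begin{equation}\label{eq:polar}
\omega(P,P')=Q(P+P')+Q(P)+Q(P').
\end{equation}
A \emph{partial ovoid} is a set of pairwise non-orthogonal points. The next statement is the two-sided version of the Oddtown bound \cite{Berlekamp} for partial ovoids.

\begin{Proposition}[Folklore, cf.\ \cite{BBIR}]\label{prop:oddtown}
Suppose that $P_x$ and $P'_y$ are points of $\w(2r-1,2)$ with $\omega(P_x,P'_y)=f(x,y)$ for all $x,y\in\F_2^n$. Then the matrix $(f(x,y))$ has $2$-rank at most $2r$. In particular, if $f(x,y)=1$ precisely when $x\neq y$, then $r\geq 2^{n-1}$.
\end{Proposition}

\begin{proof}
The matrix factors through $\F_2^{2r}$. In the special case it is $J+I$, which has even order and so satisfies $(J+I)^2=I$ over $\F_2$.
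\end{proof}

Shared randomness does not affect this bound, since we may fix its value.

\section{Spectral bounds on entangled protocols}\label{sec:spectral}

In this section we prove Theorem \ref{thm:lower} and show that the rank in Theorem \ref{thm:embedding} is nearly optimal. We write $\|H\|$ for the spectral norm of a matrix $H$. The following inequality is a standard tool for entangled protocols (see \cite{LS}).

\begin{Lemma}\label{lem:norm}
For a real matrix $H$ and vectors $u_i$, $v_j$ in a Hilbert space,
\[
\Bigl|\sum_{i,j}H_{ij}\langle u_i,v_j\rangle\Bigr|\leq\|H\|\Bigl(\sum_i\|u_i\|^2\Bigr)^{1/2}\Bigl(\sum_j\|v_j\|^2\Bigr)^{1/2}.
\]
\end{Lemma}

\begin{proof}
The sum on the left is $\langle u,(H\otimes I)v\rangle$, where $u=\bigoplus_i u_i$ and $v=\bigoplus_j v_j$.
\end{proof}

We will apply it to the matrix $((-1)^{x\cdot y})$ of order $N$, which has norm $\sqrt N$ and whose entries sum to $N$.

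\begin{Lemma}\label{lem:orth}
Suppose that $f(x,y)=g(a,b)$ whenever the messages $(a,b)$ have positive probability on input $(x,y)$. If $f(x,y)\neq f(x',y)$ for some $y$, then $u_{x,a}\perp u_{x',a}$ for every $a\in\cA$. The same holds with the roles of the players exchanged.
\end{Lemma}

\begin{proof}
Let $\Pi$ be the sum of the projections $I\otimes B_y^b$ over all $b$ with $g(a,b)=f(x,y)$. The probability of $(a,b)$ on input $(x,y)$ is $\|(I\otimes B_y^b)u_{x,a}\|^2$, and similarly for $x'$. Hence $\Pi u_{x,a}=u_{x,a}$ and $\Pi u_{x',a}=0$.
\end{proof}

Our explicit function contains both an inner product block and a large constant block. Let $N=2^{n-1}$, and for $i,j\in\F_2$ and $x,y\in\F_2^{n-1}$ define
\[
f_*\bigl((i,x),(j,y)\bigr)=
\begin{cases}
0&\text{if }i=j=0,\\
x\cdot y&\text{otherwise.}
\end{cases}
\]
Let $X_i$ be the set of Alice's inputs with first bit $i$, and define $Y_j$ in the same way for Bob. The rows indexed by $X_0$ are distinct, as are the columns indexed by $Y_0$. For a correct protocol for $f_*$, put
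\[
\bar u_a=\frac1N\sum_{x\in X_0}u_{x,a},\qquad \bar v_b=\frac1N\sum_{y\in Y_0}v_{y,b}.
\]
By Lemma \ref{lem:orth},
\begin{equation}\label{eq:average}
\|\bar u_a\|^2=\frac1{N^2}\sum_{x\in X_0}\|u_{x,a}\|^2,\qquad
\|\bar v_b\|^2=\frac1{N^2}\sum_{y\in Y_0}\|v_{y,b}\|^2 .
\end{equation}

\begin{Proposition}\label{prop:rank}
If entangled players can output points $P,P'$ of $\w(2r-1,2)$ such that $\omega(P,P')$ always equals the value of $f_*$ on their inputs, then $r\geq n-1$.
\end{Proposition}

\begin{proof}
Regard the outputs as messages in $\F_2^{2r}$. Since $f_*$ vanishes on $X_0\times Y_0$, we have
\[
\sum_{P,P'}(-1)^{\omega(P,P')}\langle\bar u_P,\bar v_{P'}\rangle=1 .
\]
The matrix $((-1)^{\omega(P,P')})$ is a Hadamard matrix of order $4^r$, so it has norm $2^r$. By \eqref{eq:average}, both $\sum_P\|\bar u_P\|^2$ and $\sum_{P'}\|\bar v_{P'}\|^2$ are equal to $1/N$. Lemma \ref{lem:norm} gives $1\leq 2^r/N$.
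\end{proof}

The next proof gives an entangled counterpart of the bound in \cite{AHMS}, for one explicit function. Privacy is what allows us to compare the two blocks of $f_*$.

\begin{proof}[Proof of Theorem \ref{thm:lower}(i)]
Consider a PSM protocol for $f_*$, and let $\mu_k$ be the distribution of the messages when the function has value $k$. By correctness, $\mu_0$ and $\mu_1$ have disjoint supports. The distribution of Alice's message does not depend on Bob's input, and some row of $f_*$ contains both values. Hence $\mu_0$ and $\mu_1$ have the same marginal $\mu_A$ on $\cA$, and $\|u_{x,a}\|^2=\mu_A(a)$ for all $x$. Likewise $\|v_{y,b}\|^2=\mu_B(b)$ for all $y$. After discarding messages that never occur, we can define matrices
\[
M_k(a,b)=\frac{\mu_k(a,b)}{\sqrt{\mu_A(a)\mu_B(b)}},\qquad
D=\frac{N+1}{2N}M_0-\frac{N-1}{2N}M_1 .
\]

First we use the block $X_1\times Y_1$, which we identify with $\F_2^{n-1}\times\F_2^{n-1}$. For unit vectors $\phi\in\R^{\cA}$ and $\chi\in\R^{\cB}$, the vectors
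\[
u_x=\sum_a\frac{\phi(a)}{\sqrt{\mu_A(a)}}\,u_{x,a},\qquad
v_y=\sum_b\frac{\chi(b)}{\sqrt{\mu_B(b)}}\,v_{y,b}
\]
have norm $1$ and satisfy $\langle u_x,v_y\rangle=\phi^\T M_{x\cdot y}\chi$. There are $N(N+1)/2$ pairs with $x\cdot y=0$ and $N(N-1)/2$ pairs with $x\cdot y=1$. So by Lemma \ref{lem:norm},
\[
N^2\,|\phi^\T D\chi|=\Bigl|\sum_{x,y}(-1)^{x\cdot y}\langle u_x,v_y\rangle\Bigr|\leq N^{3/2}.
\]
Thus $\|D\|\leq N^{-1/2}$.

Now we use the block $X_0\times Y_0$. Here $\langle\bar u_a,\bar v_b\rangle=\mu_0(a,b)$. By \eqref{eq:average}, the vectors $\bar u_a/\sqrt{\mu_A(a)}$ and $\bar v_b/\sqrt{\mu_B(b)}$ have squared norm $1/N$, and their inner product is $M_0(a,b)$. A second application of Lemma \ref{lem:norm} gives
\[
\sum_{a,b}D(a,b)M_0(a,b)\leq N^{-3/2}\sqrt{|\cA||\cB|}.
\]
Since $M_0$ and $M_1$ have disjoint supports, the left-hand side is
\[
\frac{N+1}{2N}\sum_{a,b}\frac{\mu_0(a,b)^2}{\mu_A(a)\mu_B(b)}\geq\frac12,
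\]
by the Cauchy--Schwarz inequality. Therefore $|\cA||\cB|\geq N^3/4=2^{3n-5}$.
\end{proof}

For conditional disclosure we compare two independent runs of the protocol. Collision arguments of this kind are used in \cite{AV}, and a quantum version appears in \cite{AKLMPW}.

\begin{proof}[Proof of Theorem \ref{thm:lower}(ii)]
Let $(A_{x,s}^a)$ and $(B_y^b)$ be the measurements, and let $\mu_s^{x,y}$ be the distribution of the messages. On two copies of the shared state, consider Alice's projection $\sum_aA_{x,0}^a\otimes A_{x,1}^a$ and Bob's projection $\sum_bB_y^b\otimes B_y^b$. Let $u_x$ and $v_y$ be the images of $\Phi\otimes\Phi$ under these projections. Then
\[
\langle u_x,v_y\rangle=\sum_{a,b}\mu_0^{x,y}(a,b)\,\mu_1^{x,y}(a,b).
\]
If $x\cdot y=1$, this is zero by correctness. If $x\cdot y=0$, then the two distributions are equal, say to $\mu$, with marginals $\mu_A$ and $\mu_B$. In this case $\|u_x\|^2=\sum_a\mu_A(a)^2$ and $\|v_y\|^2=\sum_b\mu_B(b)^2$. Taking $y=0$ or $x=0$ shows that none of our vectors is zero. Moreover, for $x\cdot y=0$ the Cauchy--Schwarz inequality gives
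\[
\langle u_x,v_y\rangle=\sum_{a,b}\mu(a,b)^2\geq\max\left\{\frac{\|u_x\|^2}{|\cB|},\frac{\|v_y\|^2}{|\cA|}\right\}\geq\frac{\|u_x\|\,\|v_y\|}{\sqrt{|\cA||\cB|}} .
\]
At least half of all pairs have $x\cdot y=0$. Applying Lemma \ref{lem:norm} to the normalised vectors, we obtain
\[
\frac{2^{2n-1}}{\sqrt{|\cA||\cB|}}\leq\sum_{x,y}(-1)^{x\cdot y}\frac{\langle u_x,v_y\rangle}{\|u_x\|\,\|v_y\|}\leq 2^{3n/2}.
\]
Hence $|\cA||\cB|\geq 2^{n-2}$.
\end{proof}

\section{Constructions}\label{sec:constructions}

In this section we construct the measurements of Theorem \ref{thm:embedding}, first for an arbitrary Cayley graph of $\F_2^m$. We then turn the resulting points into private messages.

\subsection{Cayley graphs and anticommuting matrices}

Let $V=\F_2^m$ and let $F\colon V\to\F_2$ be any function with $F(0)=0$. It defines the Cayley graph in which $u$ and $v$ are adjacent when $F(u+v)=1$. We represent the vertices by matrices that anticommute exactly along the edges. This is the usual Jordan--Wigner construction, which works for every graph.

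\begin{Lemma}\label{lem:gamma}
There are real symmetric matrices $\gamma_u$, $u\in V$, acting on $S=(\R^2)^{\otimes 2^m}$, such that
\[
\gamma_u^2=I\qquad\text{and}\qquad\gamma_u\gamma_v=(-1)^{F(u+v)}\gamma_v\gamma_u\quad\text{for all }u,v\in V.
\]
\end{Lemma}

\begin{proof}
Order $V$ and index the tensor factors of $S$ by its elements. Let $X_u$ and $Z_u$ act on factor $u$ as
$X=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ and
$Z=\left(\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\right)$, and put
\[
\gamma_u=X_u\prod_{v<u}Z_v^{F(u+v)} .
\]
This is a tensor product of real symmetric involutions. For $v<u$, the matrices $\gamma_u$ and $\gamma_v$ commute on every factor other than $v$. On factor $v$ they act as $Z^{F(u+v)}$ and $X$, which gives the stated sign.
\end{proof}

Let $(e_u)_{u\in V}$ be the standard basis of $\R^V$. To each vector $(a;t)\in V\times V$ we attach the linear map
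\[
\psi_{a,t}\colon S\to\R^V\otimes S,\qquad
\psi_{a,t}(\xi)=2^{-m/2}\sum_{u\in V}(-1)^{t\cdot u}\,e_u\otimes\gamma_{u+a}\xi ,
\]
and the matrix $\Pi_a^t=\psi_{a,t}\psi_{a,t}^\T$. The following proposition is the main step of the paper. It shows that these matrices tie the arbitrary function $F$ to the quadratic form $Q$.

\begin{Proposition}\label{prop:cayley}
For each $a\in V$, the matrices $(\Pi_a^t)_{t\in V}$ form a projective measurement on $\R^V\otimes S$. Moreover, $\Pi_a^t\,\Pi_b^{t'}=0$ unless
\[
(a+b)\cdot(t+t')=F(a+b).
\]
\end{Proposition}

\begin{proof}
Since the $\gamma_u$ are symmetric, we have
\begin{equation}\label{eq:gram}
\psi_{a,t}^\T\psi_{b,t'}=2^{-m}\sum_{u\in V}(-1)^{(t+t')\cdot u}\,\gamma_{u+a}\gamma_{u+b}.
\end{equation}
For $a=b$, this is $I$ if $t=t'$ and $0$ otherwise. So for fixed $a$, the $2^m$ maps $\psi_{a,t}$ are isometries with pairwise orthogonal images. Comparing dimensions, these images span $\R^V\otimes S$, which proves the first claim.

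For the second claim, replace $u$ by $u+a+b$ in \eqref{eq:gram}. This exchanges the two factors in each term, so by Lemma \ref{lem:gamma},
\begin{align*}
\psi_{a,t}^\T\psi_{b,t'}
&=(-1)^{(t+t')\cdot(a+b)}\,2^{-m}\sum_{u\in V}(-1)^{(t+t')\cdot u}\,\gamma_{u+b}\gamma_{u+a}\\
&=(-1)^{(t+t')\cdot(a+b)+F(a+b)}\,\psi_{a,t}^\T\psi_{b,t'} .
\end{align*}
If the exponent is odd, then $\psi_{a,t}^\T\psi_{b,t'}=0$, and hence $\Pi_a^t\Pi_b^{t'}=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:embedding}]
Take $V=\F_2^n\times\F_2^n$, so that $m=2n$, and let $F(x,y)=f(x,y)+f(0,0)$. The space $\R^V\otimes S$ has dimension $d=2^{2n+4^n}$. The players share the maximally entangled state $\Phi=d^{-1/2}\sum_{i=1}^d e_i\otimes e_i$ on two copies of its complexification, that is, $4^n+2n$ EPR pairs.

Alice performs the measurement of Proposition \ref{prop:cayley} with $a=(x,0)$ and obtains $\tau=(t_1,t_2)$. Bob performs it with $b=(0,y)$ and obtains $\tau'=(t_1',t_2')$. As the projections are real and symmetric, these outcomes have probability
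\[
\bigl\langle\Phi,(\Pi_a^{\tau}\otimes\Pi_b^{\tau'})\Phi\bigr\rangle=\frac1d\tr\bigl(\Pi_a^{\tau}\Pi_b^{\tau'}\bigr).
\]
Since $a+b=(x,y)$, every pair of outcomes with positive probability satisfies
\[
x\cdot(t_1+t_1')+y\cdot(t_2+t_2')=f(x,y)+f(0,0).
\]
Alice sets $t=t_2$ and $\alpha=x\cdot t_1+f(0,0)$. Bob sets $t'=t_1'$ and $\beta=y\cdot t_2'$. Then
\[
\omega(P,P')=x\cdot t'+\beta+y\cdot t+\alpha=f(x,y).\qedhere
\]
\end{proof}

\begin{Remark}\label{rem:hadamard}
The matrix with entries $(-1)^{f(x,y)+x\cdot t'+y\cdot t}$, with rows indexed by $(x,t)$ and columns by $(y,t')$, is a Hadamard matrix of order $4^n$ that contains $((-1)^{f(x,y)})$. By \cite{CM,Gromada}, it is quantum equivalent to the Hadamard matrix obtained from $f=0$, which suggests a statement like Theorem \ref{thm:embedding}. Those results are formulated for operator algebras that may be infinite-dimensional, whereas our protocols need a finite-dimensional state.
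\end{Remark}

\subsection{Private simultaneous messages}

The points in Theorem \ref{thm:embedding} lie outside a fixed hyperplane of $\w(2n+1,2)$. For $p=(x;t)\in\F_2^{2n}$ and $\alpha\in\F_2$, write $[p,\alpha]$ for the point $(x,1;t,\alpha)$. If $\omega_0$ and $Q_0$ denote the symplectic and quadratic forms on $\F_2^{2n}$, then
\[
\omega\bigl([p,\alpha],[p',\beta]\bigr)=\omega_0(p,p')+\alpha+\beta .
\]
We hide the two points with the standard classical protocol for a bilinear form (cf.\ \cite{FKN,IK}). For quantum messages we add a two-sender form of superdense coding \cite{BW}, as is done for the equality function in \cite{KN}.

\begin{proof}[Proof of Theorem \ref{thm:psm}]
The players first use Theorem \ref{thm:embedding} to obtain points $[p,\alpha]$ and $[p',\beta]$. They also share independent uniformly random elements $\rho,\rho'\in\F_2^{2n}$ and $\kappa\in\F_2$. Alice computes
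\[
q=p+\rho,\qquad c=\alpha+\omega_0(p,\rho')+\kappa,
\]
and Bob computes
\[
q'=p'+\rho',\qquad c'=\beta+\omega_0(\rho,q')+\kappa .
\]
Put $R=[q,c]$ and $R'=[q',c']$. By bilinearity, $\omega_0(q,q')=\omega_0(p,p')+\omega_0(p,\rho')+\omega_0(\rho,q')$, and so
\[
\omega(R,R')=\omega_0(p,p')+\alpha+\beta=f(x,y).
\]
Fix the inputs and the measurement outcomes. The map $(\rho,\rho',\kappa)\mapsto(q,q',c)$ is a bijection, and $c'$ is determined by $q$, $q'$, $c$ and $f(x,y)$. Therefore $(q,c,q',c')$ is uniformly distributed on the solutions of
\[
\omega_0(q,q')+c+c'=f(x,y).
\]
This distribution depends only on $f(x,y)$, and this remains true after averaging over the measurement outcomes. Sending $(q,c)$ and $(q',c')$ proves (i).

For (ii), Alice forms the string $W=(q,Q(R),0)$ and Bob forms $W'=(q',Q(R'),0)$, both of length $2n+2$. They split these strings into pairs of bits and use $n+1$ further EPR pairs. If the $k$-th pair of bits is $(i,j)$ for Alice and $(i',j')$ for Bob, then they apply $X^iZ^j$ and $X^{i'}Z^{j'}$ to their halves of the $k$-th EPR pair, and send these halves to the referee. Up to a sign, the resulting two-qubit state is the Bell state obtained by applying $X^{i+i'}Z^{j+j'}$ to one half. So the referee receives the element of the Bell basis indexed by $W+W'$.

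The string $W+W'$ is a function of $(R,R')$, so the state of the messages depends only on $f(x,y)$. The referee can read $W+W'$ by measuring in the Bell basis. Since $Q(R+R')=Q_0(q+q')$, equation \eqref{eq:polar} gives
\[
f(x,y)=Q_0(q+q')+\bigl(Q(R)+Q(R')\bigr),
\]
and both terms are determined by $W+W'$.
\end{proof}

\subsection{Conditional disclosure of secrets}

In this model the referee already knows the first half of each point, so only the second halves need to be sent.

\begin{Lemma}\label{lem:mask}
Let $a,b\in\F_2^r$ be nonzero and let $M$ be a uniformly random $r\times r$ matrix over $\F_2$. Then $(M^\T a,Mb)$ is uniformly distributed on the hyperplane
\[
\{(z,z')\in\F_2^r\times\F_2^r : b\cdot z+a\cdot z'=0\}.
\]
\end{Lemma}

\begin{proof}
The map $M\mapsto(M^\T a,Mb)$ is linear, so it suffices to determine its image. A functional $(z,z')\mapsto g\cdot z+g'\cdot z'$ vanishes on the image if and only if $ag^\T=g'b^\T$. As $a$ and $b$ are nonzero, the only solutions over $\F_2$ are $(g,g')=(0,0)$ and $(g,g')=(b,a)$.
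\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cds}]
Write the points from Theorem \ref{thm:embedding} as $P=(a;h)$ and $P'=(b;h')$, where $a=(x,1)$ and $b=(y,1)$. The players share a uniformly random bit $\kappa$ and an independent uniformly random square matrix $M$ of order $n+1$. Alice sends $s+\kappa$ and $z=\kappa h+M^\T a$, and Bob sends $z'=\kappa h'+Mb$. The total length is $2n+3$.

Fix the inputs, the measurement outcomes and $\kappa$. By Lemma \ref{lem:mask}, the pair $(z,z')$ is uniformly distributed on the solutions of
\[
b\cdot z+a\cdot z'=\kappa\,\omega(P,P')=\kappa f(x,y).
\]
If $f(x,y)=1$, then the referee, who knows $a$ and $b$, recovers $\kappa$ and hence $s$. If $f(x,y)=0$, then $(z,z')$ is independent of $\kappa$. In this case $s+\kappa$ is a uniformly random bit independent of $(z,z')$, so the messages have the same distribution for both values of $s$.
\end{proof}

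The same construction applies when the secret is a qubit, as in \cite{ABMSV,AKLMPW}.

\begin{Corollary}
For every $f$, entangled players can disclose a qubit conditionally on $f(x,y)=1$, with perfect correctness and perfect privacy, by sending one qubit and $4n+4$ bits.
\end{Corollary}

\begin{proof}
Alice applies $X^{\kappa_1}Z^{\kappa_2}$ to the qubit and sends it, where $\kappa_1,\kappa_2$ are shared random bits. For each $\kappa_i$, the players send a pair $(z,z')$ as above, using independent measurements and matrices. If $f(x,y)=1$, the referee learns both bits and decodes. Otherwise the classical messages are independent of $(\kappa_1,\kappa_2)$, and the qubit that the referee receives is maximally mixed and uncorrelated with everything else.
\end{proof}

\section{Conclusion}

We have shown that entanglement reduces every Boolean function of two $n$-bit inputs to the form of a binary symplectic space of rank $n+1$, without any communication (Theorem \ref{thm:embedding}). As a result, the worst function has linear cost for private simultaneous messages and for perfect conditional disclosure of secrets. The classical problems remain open. Our results do show that any superlinear lower bound on their communication must use an argument that fails for entangled players.

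The leading constants are not determined. For PSM with classical messages the constant lies between $3$ and $4$, and Proposition \ref{prop:rank} shows that improving our protocol would need more than a polar space of smaller rank. It would also be interesting to know whether allowing a small error makes sublinear CDS possible for every function, since our lower bound applies only to perfect protocols.

Finally, our measurements use exponentially many EPR pairs, and the cancellation in Proposition \ref{prop:cayley} involves exactly two players. We ask how little entanglement is compatible with linear communication, and whether every function of three $n$-bit inputs has an entangled PSM protocol of polynomial cost.

\end{document}
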